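# Binder Cumulant and Order Parameter Distribution of the 2D XY Model: Finite Size Scaling at All Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite size scaling laws for the magnetization of the two dimensional XY model on an $L\times L$ torus, uniformly through the Kosterlitz–Thouless transition. The Binder cumulant is comparable to $\min(1,\xi^2/L^2)$, where $\xi$ is the correlation length, and it stays a fixed distance below its ordered value $3/4$. In particular hyperscaling holds. The normalized magnetization has a uniformly smooth density. The plateau at the origin and the maximum of the order parameter distribution are both comparable to the inverse root mean square magnetization. The proofs use no low temperature expansion and no scaling limit.

## 1 Introduction

Telling an ordered phase from a line of critical points is an old difficulty of finite size analysis. Iñiguez, Marinari, Parisi and Ruiz-Lorenzo [1] illustrated it by comparing the 3D Ising spin glass with the 2D XY model. In their XY simulations the Binder cumulants of different sizes merge at low temperature. The distribution of the magnetization has a peak that drifts slowly towards zero and a plateau that slowly rises. They explained the data by a scaling argument, which assumes that the distribution has a single scale $L^{-\eta/2}$.

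Much has been proved about the XY model, before and since. The Kosterlitz–Thouless (KT) phase exists and has power law correlations [2, 3]. Park and Wu [4] found sharp two point asymptotics for the low temperature Villain model. Recent preprints obtain the convergence of the XY spin field with fixed boundary spins to imaginary Gaussian chaos, at low temperature [5] and at the transition [6]. They also obtain the critical exponent $\eta=1/4$ [7] and the critical center magnetization [8]. The continuum chaos is known to have a smooth density [9].

These results do not settle the picture of [1]. Convergence in law does not control the height of a density, and limits at a fixed temperature do not describe the crossover at $L\approx\xi$. On the torus, the distribution and its Binder cumulant have been computed within spin wave and renormalization group approximations [10, 11]. We know of no earlier proof of either theorem below.

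The main tool is a comparison of boundary conditions. For the Wolff clusters of the first spin component, the most favorable boundary condition is $\theta=0$ and the least favorable is $\theta=\pi/2$. They differ by a rotation, and in two dimensions a rotation of the interior has a bounded cost.

Several ingredients are borrowed.

- The monotone cluster representation comes from [12].
- The pair of opposite spin waves is Pfister's [13]. Spin wave upper bounds on crossing probabilities, like Lemma 3, appear in [14].
- The crossing arguments follow Kesten [15] and use the theorem of Köhler-Schindler and Tassion [16].
- Comparing generating functions to detect non-Gaussian behavior follows Newman [17].
- Camia, Garban and Newman [18] used isolated clusters to bound a characteristic function in the critical Ising model, where the cluster sizes are known. Here they are not known.

Section 2 defines the model and proves the comparison. Section 3 treats first the Binder cumulant and then the probability distribution. Section 4 contains the conclusions.

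## 2 Model, Observables and Tools

### 2.1 Observables

On the torus $(\mathbb Z/L\mathbb Z)^2$, $L\ge3$, the angles $\theta_x$ have weight $\exp(\beta\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y))$. Put $M_A=\sum_{x\in A}\cos\theta_x$, and write $M$ when $A$ is the whole torus. As in [1], let $m_1=|M|/L^2$, let $P_L$ be its density, and define

$$s=\langle M^2\rangle^{1/2},\qquad \bar m_L=\langle m_1^2\rangle^{1/2}=\frac{s}{L^2},\qquad B_L=\frac12\Big(3-\frac{\langle M^4\rangle}{s^4}\Big).$$

Let $G(n)=\langle\cos(\theta_0-\theta_{ne_1})\rangle$ in the infinite volume limit of free boxes. Define $\xi^{-1}=-\lim n^{-1}\log G(n)$ and $\beta_{KT}=\inf\{\beta:\xi=\infty\}$.

We fix an arbitrary interval $[\beta_0,\beta_1]\subset(0,\infty)$ and take $\beta$ in it. Positive constants $c,C$ depend only on this interval, unless stated otherwise. The notation $f\asymp g$ means $cg\le f\le Cg$.

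Let $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$, or its image in the torus, and put $s(r)=\langle M_{\Lambda_r}^2\rangle^{1/2}$. Thus $s=s(L)$. Correlations are nonnegative, so splitting a box into smaller ones gives

$$s(r)\le s(R)\le 4(R/r)^2s(r),\qquad 1\le r\le R.\tag{1}$$

### 2.2 Known results that we use

We use the Griffiths and FKG inequalities and the basic properties of the FK–Ising model [19], together with the following three results.

**Ginibre inequality [20].** Freezing a set of spins at $\theta=0$ increases the mean of every product of factors $\cos\theta_x$.

**Lee–Yang theorem [21].** The function $h\mapsto\langle e^{hM_A}\rangle$ has only imaginary zeros. It is even and of exponential type, so it equals $\prod_j(1+h^2/t_j^2)$ with real $t_j$. It follows [17] that

$$\langle M_A^{2k}\rangle\le(2k-1)!!\,\langle M_A^2\rangle^k,\qquad \langle e^{hM_A}\rangle\le e^{h^2\langle M_A^2\rangle/2}.\tag{2}$$

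For the whole torus $\sum t_j^{-2}=s^2/2$ and $\sum t_j^{-4}=B_Ls^4/6$. The inequality $\log(1+y)\ge y-y^2/2$ then gives

$$\log\langle e^{hM}\rangle\ge \tfrac12(hs)^2-\tfrac1{12}B_L(hs)^4.\tag{3}$$

**Crossing theorem [16, Theorem 1].** Let $H(j,k)$ be the event of an open horizontal crossing of $[-j,j]\times[-k,k]$. There is an increasing homeomorphism $\psi$ of $[0,1]$ such that $\mathbb P(H(4k,k))\ge\psi(\mathbb P(H(k,4k)))$ for all $k\ge1$. This holds for every positively associated bond percolation on $\mathbb Z^2$ that is invariant under the lattice symmetries.

### 2.3 Clusters and boundary conditions

Write $\cos\theta_x=a_x\sigma_x$ and $\sin\theta_x=b_x\tau_x$, with signs $\sigma_x,\tau_x$ and $a_x,b_x\ge0$. Given the angles, open each edge $xy$ independently with probability $1-\exp(-2\beta(\cos\theta_x\cos\theta_y)_+)$. Let $\omega$ be the set of open edges, and order the pairs $X=(a,\omega)$ coordinatewise.

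Given $a$, the fields $\sigma$ and $\tau$ are independent Ising models with couplings $\beta a_xa_y$ and $\beta b_xb_y$, and $\omega$ is the FK configuration of $\sigma$. Hence on the torus, given $X$,

$$M=\sum_{\mathcal C}\sigma_{\mathcal C}w_{\mathcal C},\qquad w_{\mathcal C}=\sum_{x\in\mathcal C}a_x,\tag{4}$$

where the clusters $\mathcal C$ carry independent fair signs.

For finite $D\subset\mathbb Z^2$, let $\partial D$ be its outer vertex boundary. Let $X_D$ consist of $a$ on $D$ and of $\omega$ on the edges meeting $D$. We call the rest of $X$ the *exterior* of $D$. Let $\mathbb P_D^+$ and $\mathbb P_D^-$ be the measures with $\theta=0$ and $\theta=\pi/2$ on $\partial D$, respectively.

A *measure* will mean one of these, or the measure on a torus or a free box. It *contains* $D$ if $D\cup\partial D$ sits in its graph as it does in $\mathbb Z^2$ and no spin of $D$ is frozen. The first lemma is essentially known [12, 22]; we include the proof.

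**Lemma 1.** *Under every measure $X$ is positively associated. If the measure contains $D$ and $F$ is an increasing function of $X_D$, then*

$$\mathbb E_D^-F\le\mathbb E[F\mid\text{exterior of }D]\le\mathbb E_D^+F.$$

*On a torus containing $D$ we also have $\langle F\rangle_D^-\le\langle F\rangle\le\langle F\rangle_D^+$ whenever $F$ is a product of an even number of factors $\cos\theta_x$ with $x\in D$.*

*Proof.* Relative to a product measure, the density of $a$ is proportional to the product of the two Ising partition functions. Its logarithmic derivative in $a_x$ is

$$\beta\sum_{y\sim x}\Big(a_y\langle\sigma_x\sigma_y\rangle_a-\frac{a_x}{b_x}\,b_y\langle\tau_x\tau_y\rangle_a\Big).\tag{5}$$

By Griffiths' inequality this increases with $a_z$ for each $z\ne x$. So $a$ satisfies the FKG lattice condition. Given $a$, the configuration $\omega$ is positively associated and stochastically increasing in $a$. This proves association.

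Now condition on the exterior of $D$. Formula (5) still holds for $x\in D$. The $\sigma$ model now lives on the edges meeting $D$, with boundary spins identified according to the exterior clusters. Fix the values of $a$ in $D$. By Griffiths' inequality, (5) is largest when $a=1$, $b=0$ and $\sigma$ is wired on $\partial D$. It is smallest when $a=0$, $b=1$ and $\tau$ is wired. These cases are $\mathbb P_D^+$ and $\mathbb P_D^-$. The density ratios are therefore monotone, and FKG orders the three laws of $a$. The conditional FK laws of $\omega$ are ordered in the same way.

For a product of cosines the upper bound is Ginibre's inequality. Its conditional mean given $X$ is the product of the $a_x$, times the indicator that each cluster contains an even number of the factors. Using only the edges inside $D$ gives a smaller, increasing function of $X_D$. The $\mathbb P_D^-$ mean of that function is $\langle F\rangle_D^-$, which proves the lower bound. ∎

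In particular each edge is open with probability at least $c$.

**Lemma 2.** *Let $n\ge1$ and $K=e^{5\pi^2\beta_1/2}$. Let $F\ge0$ depend only on the angles in $\Lambda_{n+1}$, and be unchanged when $\pi$ is added to all of them. Then $\langle F\rangle^+_{\Lambda_{2n}}\le K\langle F\rangle^-_{\Lambda_{2n}}$.*

*Proof.* Let $f=1$ on $\Lambda_{n+1}$ and $f=0$ outside $\Lambda_{2n}$, with $f$ affine in $|x|_\infty$ in between. Then $\sum(\nabla f)^2\le20$. Let $W$ be the Boltzmann weight with zero boundary angles. Since $\cos(y+z)+\cos(y-z)\ge2\cos y-z^2$,

$$W(\theta)\le K\,W(\theta+\tfrac\pi2f)^{1/2}\,W(\theta-\tfrac\pi2f)^{1/2}.$$

Multiply by $F$, integrate, apply Cauchy–Schwarz and change variables. This gives

$$\langle F\rangle^+\le K\big(\langle F(\theta-\tfrac\pi2)\rangle^+\,\langle F(\theta+\tfrac\pi2)\rangle^+\big)^{1/2}.$$

By periodicity and rotation invariance, both factors equal $\langle F\rangle^-$. ∎

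The lemma applies to the conditional mean, given $\theta$, of any nonnegative function of $X_{\Lambda_n}$. Together with Lemma 1 it gives

$$\mathbb EF\le K\,\mathbb E'F\qquad\text{for increasing }F=F(X_{\Lambda_n})\ge0.\tag{6}$$

Here $\mathbb E$ and $\mathbb E'$ are any two measures containing $\Lambda_{2n}$, and either may be conditioned on the exterior of $\Lambda_{2n}$. Likewise, on a torus containing $\Lambda_{2n}$, and for $F=M_A^2$ or $F=\cosh(hM_A)$ with $A\subset\Lambda_n$,

$$\langle F\rangle\le\langle F\rangle^+_{\Lambda_{2n}}\le K\langle F\rangle^-_{\Lambda_{2n}}\le K\langle F\rangle.\tag{7}$$

**Lemma 3.** *Suppose the measure contains $D=\Lambda_{2n}\setminus\Lambda_n$. Given the exterior of $D$, the event $\Lambda_n\not\leftrightarrow\partial\Lambda_{2n}$ has probability at least $e^{-6\pi^2\beta_1}$.*

*Proof.* By Lemma 1 it suffices to consider $\mathbb P^+_D$. There the probability equals $Z^{\pi,0}/Z^{0,0}$, where the superscripts give the angles on the inner and outer boundaries. Take $f$ equal to $1$ on $\Lambda_n$, equal to $0$ outside $\Lambda_{2n}$, and affine in $|x|_\infty$ in between. Then $\sum(\nabla f)^2\le12$. Substitute $\theta+\pi f$ in the numerator and use Jensen's inequality. The sine terms vanish by the symmetry $\theta\to-\theta$, so the ratio is at least $\exp(-\frac12\beta\pi^2\sum(\nabla f)^2)$. ∎

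## 3 Results

Let $u(n)=\langle\cos\theta_0\rangle^+_{\Lambda_n}$. By Ginibre's inequality it decreases with $n$.

**Theorem 1 (Binder cumulant).** *For all $L\ge3$ and $\beta\in[\beta_0,\beta_1]$, with $n=\lceil\min(L,\xi)\rceil$,*

$$B_L\asymp\min(1,\xi^2/L^2),\qquad \bar m_L^2\asymp\min(1,\xi^2/L^2)\,G(n),\qquad G(n)\asymp u(n)^2.$$

*In particular, $\inf_LB_L>0$ if and only if $\beta\ge\beta_{KT}$.*

**Theorem 2 (probability distribution).** *The following hold uniformly for $\beta\in[\beta_0,\beta_1]$.*

*(a) For all $L\ge3$,*

$$|\langle e^{itM}\rangle|\le Ce^{-c|t|s}\quad(|t|\le1),\qquad |\langle e^{itM}\rangle|\le(1+|t|)^{-cL^2}\quad(|t|\ge1).$$

*(b) Let $p_L$ be the density of $M/s$. Every sequence of pairs $(\beta,L)$ with $L\to\infty$ has a subsequence along which $p_L$ converges to a strictly positive, real analytic density. The convergence is uniform on $\mathbb R$, and so is that of each derivative.*

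*(c) For $L\ge C$,*

$$\frac{\sqrt2}{\pi\,\bar m_L}\le P_L(0)\le\max P_L\le\frac C{\bar m_L},\qquad \Big|\frac{P_L(m)}{P_L(0)}-1\Big|\le C\,\frac{m^2}{\bar m_L^2}.$$

*Moreover $\langle m_1\rangle\asymp\bar m_L$, and every maximum of $P_L$ lies in $[0,C\bar m_L]$.*

*(d) $B_L\le\frac34-c$ for all $L\ge3$.*

### 3.1 The correlation length

For a small absolute constant $\varepsilon>0$, chosen in Lemma 4, define

$$\ell=\inf\{n\ge1:\ \mathbb P^+_{\Lambda_{4n}}(\Lambda_n\leftrightarrow\partial\Lambda_{2n})<\varepsilon\}\in\mathbb N\cup\{\infty\}.$$

**Lemma 4.** *If $\ell<\infty$, then $\mathbb P(\Lambda_\ell\text{ is connected to a site outside }\Lambda_{k\ell})\le Ce^{-k}$. This holds on every torus with $L\ge20\ell$, and in every free box containing $\Lambda_{(k+10)\ell}$.*

*Proof.* We may assume $k\ge20$. Choose a grid with spacings between $\ell$ and $2\ell$. Call a grid point $z$ bad if $z+\Lambda_\ell\leftrightarrow z+\partial\Lambda_{2\ell}$. The connection produces a self-avoiding chain of at least $ck$ neighboring bad points, starting near the origin.

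In a chain of $j$ points, at least $cj$ have boxes $z+\Lambda_{4\ell}$ with no edge in common. By Lemma 1 and successive conditioning, the chain is bad with probability at most $\varepsilon^{cj}$. There are at most $C8^j$ chains. These constants are absolute, so a small $\varepsilon$ gives the claim. ∎

In Lemmas 5 and 6 and in (8)–(11), $\mathbb P$ is the measure on an auxiliary torus, large enough to contain every box that appears. The estimates do not depend on its size. Constants may also depend on a fixed number $\rho\ge1$, which will only take values determined by $\beta_0,\beta_1$.

**Lemma 5.** *A rectangle with $h$ rows and at most $\rho\min(h,\ell)$ columns has an open horizontal crossing with probability at least $c$. Consequently, for $r\le\rho\ell$, an open circuit in $\Lambda_{2r}$ surrounds $\Lambda_r$ with probability at least $c$. Moreover $\xi\asymp\ell$, with both sides possibly infinite.*

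*Proof.* If $2k<\ell$, then (6) gives $\mathbb P(\Lambda_{2k}\leftrightarrow\partial\Lambda_{4k})\ge\varepsilon/K$. This event forces one of four rotated translates of $H(k,4k)$. So $\mathbb P(H(k,4k))\ge\varepsilon/4K$.

The periodic lift of $\omega$ to $\mathbb Z^2$ is invariant and positively associated. The crossing theorem therefore gives $\mathbb P(H(4k,k))\ge c$. Take $k=\lfloor(\min(h,\ell)-1)/2\rfloor$ and glue a bounded number of crossings by FKG. If $\min(h,\ell)\le2$, simply open a bounded number of edges. Four crossings make a circuit.

In a free box,

$$\langle\cos(\theta_0-\theta_x)\rangle=2\,\mathbb E[a_0a_x\mathbf 1_{0\leftrightarrow x}].$$

So Lemma 4 gives $\xi\le C\ell$.

Conversely, fix any finite $h\le\ell$. By gluing, a rectangle with $h$ rows and $n$ columns is crossed with probability at least $c^{1+n/h}$. Join the crossing to $0$ and to $ne_1$ by opening all edges within distance $h$ of these sites. By FKG this step and the factor $a_0a_{ne_1}$ cost a constant that depends on $h$ but not on $n$. Passing to a large free box costs one factor $K$, by (6). Hence $\xi\ge ch$. ∎

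The condition $\ell<\infty$ is open in $\beta$, and $G$ increases with $\beta$. Therefore $\xi=\infty$ exactly when $\beta\ge\beta_{KT}$.

### 3.2 Scaling below the correlation length

**Lemma 6.** *There is $\kappa\in(0,1)$, depending only on the constants above, such that*

$$u(R)\ge c\,(r/R)^{1-\kappa}u(r),\qquad 1\le r\le R\le\rho\ell.$$

*Proof.* Take first $r\ge4$ and $2r\le R\le\rho\ell$. Let $q$ be the probability that $\Lambda_r\leftrightarrow\partial\Lambda_R$. Let $q^*$ be the probability of the corresponding dual connection, made of duals of closed edges.

Reveal the annuli $\Lambda_{2n}\setminus\Lambda_n$, with $n=8^jr\le R/2$, from the outside in. By Lemma 5 and (6), each contains a surrounding open circuit with conditional probability at least $c$. Thus

$$q^*\le C(r/R)^\kappa.\tag{8}$$

Next, Lemmas 5 and 3 show that two events occur together with probability at least $c$:

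- an open path crosses $[-4R,4R]\times[-R,R]$ horizontally;
- a dual circuit surrounds $z+\Lambda_{4R}$ within $z+\Lambda_{8R+1}$, where $z=(0,20R)$.

Both curves have diameter at least $8R$ and meet the segment $I=\{0\}\times[-R,30R]$.

Close all edges outside $\Lambda_{100R}$, and consider the loops that separate primal from dual clusters. One loop separates our two curves. It encloses one of them, so its diameter is at least $8R$, and it meets $I$. An open path runs along one side of this loop and a dual path along the other.

It follows that, among $CR/r$ fixed translates of $\Lambda_r$ covering a neighborhood of $I$, one has both an open and a dual connection to distance $R$. These connections use only edges of $\Lambda_{100R}$. One event is increasing and the other decreasing, so FKG gives $c\le C(R/r)\,q\,q^*$. By (8),

$$q\ge c\,(r/R)^{1-\kappa}.\tag{9}$$

We have $u(n)=\mathbb E^+_{\Lambda_n}[a_0\mathbf 1_{0\leftrightarrow\partial\Lambda_n}]$. Lemma 1 and (6) therefore give

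$$K^{-1}u(2n)\le\mathbb E[a_0\mathbf 1_{0\leftrightarrow\partial\Lambda_n}]\le u(n).\tag{10}$$

Suppose that $0\leftrightarrow\partial\Lambda_{2r}$, that an open circuit in $\Lambda_{2r}$ surrounds $\Lambda_r$, and that $\Lambda_r\leftrightarrow\partial\Lambda_R$. Then $0\leftrightarrow\partial\Lambda_R$. By FKG, (9) and (10),

$$u(R)\ge c\,u(4r)\,(r/R)^{1-\kappa}.$$

Replacing $r$ by $\lfloor r/4\rfloor$ proves the lemma for $r\ge16$. The remaining cases follow from $u(16)\ge c$. ∎

Let $x$ be at sup-distance $n$ from the origin, with $1\le n\le\rho\ell$. Freeze all spins outside the boxes of radius $\lfloor n/4\rfloor$ around $0$ and $x$. Ginibre's inequality and Lemma 6 give

$$\langle\cos\theta_0\cos\theta_x\rangle\le Cu(n)^2$$

on any torus and in large free boxes. For $n<4$ this bound is trivial.

In the other direction, join arms of length $4n$ from $0$ and from $ne_1$ by an open circuit around $\Lambda_n$. By FKG, (10) and (6), $G(n)\ge c\,u(8n)^2$. Thus

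$$G(n)\asymp u(n)^2,\qquad 1\le n\le\rho\ell.\tag{11}$$

We return to the torus of side $L$ and put $n_*=\min(L,\ell)$. For $r\le n_*$, the two point bound and Lemma 6 give

$$s(r)^2\le Cr^2\sum_{n=1}^{2r}n\,u(n)^2\le Cr^4u(r)^2.$$

If also $7r\le L$, then (7) and Ginibre's inequality give

$$Ks(r)^2\ge\big(\langle M_{\Lambda_r}\rangle^+_{\Lambda_{2r}}\big)^2\ge r^4u(3r)^2.$$

Monotonicity of $s(r)$ covers the case $7r>L$. Hence, for $1\le r\le n_*$,

$$s(r)\asymp r^2u(r),\qquad s(n_*)\ge c\,(n_*/r)^{1+\kappa}s(r).\tag{12}$$

### 3.3 The Binder cumulant: proof of Theorem 1

**Second moment and upper bound.** We claim that

$$s^2\asymp(L/n_*)^2s(n_*)^2,\qquad B_L\le C(n_*/L)^2.\tag{13}$$

For $L<20\ell$ this follows from (1) and $B_L\le1$. Suppose $L\ge20\ell$. The torus contains $c(L/\ell)^2$ disjoint translates of $\Lambda_\ell$, which gives the lower bound on $s^2$.

Let $k_*$ be the least $k\ge1$ such that all clusters meeting $\Lambda_\ell$ lie in $\Lambda_{k\ell}$. On the event $k_*=k$, and for $j=1,2$,

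$$\sum_{\mathcal C\cap\Lambda_\ell\ne\emptyset}w_{\mathcal C}^{2j}\le\mathbb E[M_{\Lambda_{k\ell}}^2\mid X]^j.$$

By Cauchy–Schwarz, Jensen's inequality, Lemma 4, (2) and (1), the mean of the left side is at most

$$C\sum_ke^{-k/2}s(k\ell)^{2j}\le Cs(\ell)^{2j}.$$

Covering the torus by translates of $\Lambda_\ell$, we obtain

$$\mathbb E\sum_{\mathcal C}w_{\mathcal C}^{2j}\le C(L/\ell)^2s(\ell)^{2j}.$$

By (4), the case $j=1$ is the upper bound on $s^2$. Also

$$\langle M^4\rangle=3\,\mathbb E\Big(\sum w_{\mathcal C}^2\Big)^2-2\,\mathbb E\sum w_{\mathcal C}^4\ge3s^4-2\,\mathbb E\sum w_{\mathcal C}^4.$$

So $B_L\le s^{-4}\,\mathbb E\sum w_{\mathcal C}^4$, and the case $j=2$ completes (13).

**Lower bound.** Let $1\le r\le L/30$ and $h=1/s(r)$. Partition the torus into at most $C(L/r)^2$ rectangles $A$, each inside a box $z_A+\Lambda_r$, with the centers on a grid of spacing comparable to $r$. Color the rectangles with an absolute number $J$ of colors, so that the boxes $z_A+\Lambda_{2r}$ of one color have no edge in common.

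Apply Hölder's inequality over the colors. For each color, freeze all spins outside its boxes. Ginibre's inequality gives

$$\langle e^{hM}\rangle\le\prod_A\Big(\langle e^{JhM_A}\rangle^+_{z_A+\Lambda_{2r}}\Big)^{1/J}.$$

Since $e^y\le2\cosh y$, (7) and (2) bound each expectation by $2Ke^{J^2/2}$. Therefore

$$\log\langle e^{hM}\rangle\le C_1(L/r)^2.\tag{14}$$

On the other hand, (12) and (13) give

$$(hs)^2\ge c\,(L/r)^2(n_*/r)^{2\kappa}.$$

Choose a constant $N\ge30$ with $cN^{2\kappa}\ge4C_1$.

If $n_*\ge N$, take $r=\lfloor n_*/N\rfloor$. The right side of (14) is then at most $(hs)^2/4$, so (3) forces $B_L\ge3/(hs)^2$. By (13) and (1), $(hs)^2\le C(L/n_*)^2$. Hence $B_L\ge c(n_*/L)^2$.

If $n_*<N$, then $L^2/2\le s^2\le CL^2$. With $h=8$ we have $\log\langle e^{hM}\rangle\le8L^2\le(hs)^2/4$. Again (3) gives $B_L\ge c/L^2\ge c'(n_*/L)^2$.

We have proved $B_L\asymp(n_*/L)^2$. Equations (12) and (13) give $\bar m_L^2\asymp(n_*/L)^2u(n_*)^2$. The theorem now follows from $\ell\asymp\xi$, Lemma 6 and (11). ∎

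### 3.4 The probability distribution: proof of Theorem 2

This proof uses only Section 2. The point is that the single number $s(r)$ bounds the weight of isolated clusters from both sides.

**Lemma 7.** *Let $1\le r\le L/30$. There is an event $\mathcal G$, determined by $X_{\Lambda_{12r}}$, whose conditional probability given the exterior of $\Lambda_{12r}$ is at least $c$. On $\mathcal G$, all clusters meeting $\Lambda_r$ lie in $\Lambda_{6r}$ and*

$$c\,s(r)^2\le\sum_{\mathcal C\cap\Lambda_r\ne\emptyset}w_{\mathcal C}^2\le C\,s(r)^2.$$

*Proof.* Define the increasing functions

$$Y=\sum_{x,y\in\Lambda_r}a_xa_y\mathbf 1_{x\leftrightarrow y\text{ in }\Lambda_{2r}},\qquad Y'=\sum_{x,y\in\Lambda_{6r}}a_xa_y\mathbf 1_{x\leftrightarrow y\text{ in }\Lambda_{6r}}.$$

Under $\mathbb P^-_{\Lambda_{2r}}$ the boundary edges are closed, so $Y$ is the conditional mean of $M_{\Lambda_r}^2$ given $X$. By (7), its mean is at least $s(r)^2/K$. By Jensen's inequality, Lemma 1 and (2), its second moment is at most $3s(r)^4$.

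The Paley–Zygmund inequality shows that $Y\ge s(r)^2/2K$ with probability at least $1/(12K^2)$. By Lemma 1, the same bound holds on the torus given the exterior of $\Lambda_{2r}$.

The event $\Lambda_{3r}\not\leftrightarrow\partial\Lambda_{6r}$ is determined by that exterior. By Lemma 3, the two events occur together with probability at least some $c_2>0$, given the exterior of $\Lambda_{12r}$.

Under the same conditioning, (6) and (1) bound the mean of $Y'$ by $Ks(6r)^2\le Cs(r)^2$. So for a large constant $C_2$, the event $Y'>C_2s(r)^2$ has conditional probability at most $c_2/2$.

Let $\mathcal G$ be the intersection of the first two events with $\{Y'\le C_2s(r)^2\}$. On $\mathcal G$ the sum in the statement lies between $Y$ and $Y'$. ∎

**Proof of (a).** Let $t>0$ and $\varphi(t)=\langle e^{itM}\rangle$. By (4),

$$|\varphi(t)|\le\mathbb E\prod_{\mathcal C}|\cos(tw_{\mathcal C})|.$$

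Fix a small $\delta\in(0,1)$, and suppose $ts(r)\le\delta$ and $r\le L/30$. On $\mathcal G$, every cluster meeting $\Lambda_r$ has $tw_{\mathcal C}\le1$. Since $0\le\cos y\le e^{-y^2/2}$ for $|y|\le1$, these clusters contribute a factor at most $e^{-ct^2s(r)^2}$.

The torus contains $\lfloor L/30r\rfloor^2$ translates of $\Lambda_{12r}$ with no edge in common. The clusters supplied by different boxes are distinct. Successive conditioning gives

$$|\varphi(t)|\le\exp\big(-c(L/r)^2t^2s(r)^2\big).\tag{15}$$

Suppose $t\le\delta/9$ and $L\ge30$. Since $s(1)\le9$, there is a largest $r\le L/30$ with $ts(r)\le\delta$.

- If $r=\lfloor L/30\rfloor$, then $ts\le C$ by (1), and the claim is trivial.
- Otherwise (1) gives $ts(r)\ge\delta/16$ and $(L/r)^2\ge s/(4s(r))\ge ts/(4\delta)$. Then (15) yields $|\varphi(t)|\le e^{-cts}$.

For $L<30$ and $t\le1$ the claim is again trivial.

Now let $t\ge\delta/9$. Choose at least $L^2/5$ pairwise nonadjacent sites and condition on all other spins. The chosen spins are independent, each in a field of modulus at most $4\beta_1$. Let $g(t)$ be the supremum of $|\langle e^{it\cos\theta}\rangle|$ for one spin over such fields.

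The function $g$ is continuous, is less than $1$ for $t>0$, and is $O(t^{-1/2})$ by stationary phase. So $g(t)\le(1+t)^{-c}$ for $t\ge\delta/9$, and $|\varphi(t)|\le(1+t)^{-cL^2}$. Because $s\le L^2$, this also covers the range $\delta/9\le t\le1$.

**Proof of (b).** The characteristic function of $M/s$ is $\varphi(v/s)$. By (a), it is at most $Ce^{-c|v|}$ in modulus for $|v|\le s$. Moreover, for each $k$,

$$\int_{|v|>s}|v|^k|\varphi(v/s)|\,dv\le2L^{2k+2}\int_1^\infty t^k(1+t)^{-cL^2}dt\longrightarrow0.$$

Fourier inversion bounds each derivative of $p_L$ uniformly for large $L$.

The variables $M/s$ are tight. Along a weakly convergent subsequence, dominated convergence gives uniform convergence of $p_L$ and of each derivative. The limit $p$ has a Fourier transform bounded by $Ce^{-c|v|}$, so it is real analytic.

Let $U=|\sum_xe^{i\theta_x}|/s$. Then $\langle U^2\rangle=2$, and $M/s=U\cos\Theta$ with $\Theta$ uniform and independent of $U$. Passing to a further subsequence, the limit has the same form. For any continuous density of this form,

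$$p(y)\ge\frac1\pi\,\mathbb E\big[U^{-1}\mathbf 1_{U>|y|}\big].\tag{16}$$

Indeed, the conditional density given $U$ is $\pi^{-1}(U^2-y^2)^{-1/2}$ on $|y|<U$. This gives (16) almost everywhere, and the right side is right continuous in $|y|$.

An analytic density cannot have bounded support. So the limiting $U$ is unbounded, and (16) shows that $p>0$ everywhere.

**Proof of (c).** We have $P_L(m)=2p_L(m/\bar m_L)/\bar m_L$. By (16) and Jensen's inequality, $p_L(0)\ge1/(\pi\sqrt2)$. The two displayed estimates follow because $p_L$ is even and both $p_L$ and $p_L''$ are bounded.

Since $p_L'$ is bounded, the interval of length one around any maximum has probability at least $c$. Chebyshev's inequality places that interval within distance $C$ of the origin. Finally, (2) and Hölder's inequality give $\langle m_1\rangle\asymp\bar m_L$.

**Proof of (d).** Averaging over $\Theta$ gives

$$B_L=\tfrac34-\tfrac3{16}\operatorname{Var}(U^2).$$

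Suppose the variance tended to zero along a sequence with $L\to\infty$. Then $M/s$ would converge to $\sqrt2\cos\Theta$, which has bounded support, contradicting (b). For each fixed $L$ the variance is positive and continuous in $\beta$. ∎

### 3.5 Consequences and comparison with the data

For every $\beta\ge\beta_{KT}$ and large $L$, the two theorems give

$$c\le B_L\le\tfrac34-c,\qquad P_L(0)\asymp\max P_L\asymp\langle m_1\rangle^{-1}\asymp G(L)^{-1/2}\asymp u(L)^{-1}.$$

Wherever $G(n)=n^{-\eta+o(1)}$, the plateau and the maximum both grow as $L^{\eta/2+o(1)}$. The result of [7] thus gives $P_L(0)=L^{1/8+o(1)}$ at $\beta_{KT}$. The preprint [8] states that $u(n)\sim An^{-1/8}(\log n)^{1/16}$ there, assuming inputs from its companion papers. Granting this, $P_L(0)\asymp L^{1/8}(\log L)^{-1/16}$. Neither theorem relies on these preprints.

For $\beta<\beta_{KT}$ and $L\ge\xi$, Theorem 1 gives

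$$L^2\bar m_L^2\asymp\xi^2G(\lceil\xi\rceil),\qquad B_L\,(L/\xi)^2\asymp1,$$

uniformly as $\beta\uparrow\beta_{KT}$. The first relation is Fisher's scaling relation for the susceptibility. The second is hyperscaling: the renormalized four point coupling stays bounded away from zero and infinity.

Table 1 of [1] lists $P_L(0)$ and $\langle m_1^2\rangle$ at $\beta=1.3$ for $L=16,32,64,128,256$. Its entries give $P_L(0)\,\bar m_L=0.44,\ 0.47,\ 0.47,\ 0.43,\ 0.47$, with errors between $0.01$ and $0.04$. These values agree, within the errors, with a constant close to our lower bound $\sqrt2/\pi\approx0.45$.

## 4 Conclusions

In the KT phase the Binder cumulants of all sizes lie in a fixed band, away from both the Gaussian and the ordered value. Above the transition temperature they leave this band when $L$ is of order $\xi$. At every temperature the order parameter distribution is smooth on the single scale $\bar m_L$, and its plateau rises at the rate at which this scale shrinks. For the XY model, this proves the scaling picture of [1] for the heights and the moments, and extends it uniformly through the transition.

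Some questions are not answered here. We do not prove that $B_L$ converges in the KT phase. We bound the position of the peak only from above. Our constants depend on $\beta_0$ and $\beta_1$.

We prove nothing about the spin glass, where the monotonicity and the continuous symmetry used here are absent. The theorems do make the comparison of [1] more precise. A spin glass that imitated the XY model would keep $P(0)\,\overline{\langle q^2\rangle}^{\,1/2}$ between two positive constants while $P(0)$ diverged.
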